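\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\bK}{\mathbb K}\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}\newcommand{\cL}{\mathcal L}
\newcommand{\m}{\mathfrak m}\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}\newcommand{\g}{\mathfrak g}\newcommand{\p}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}\newcommand{\rb}{\overline\rho}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}
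\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{de}{Definition}

\title[$K$-groups of imaginary quadratic rings]{On the even $K$-groups of imaginary quadratic rings and Eisenstein congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the groups $K_{10}$, $K_{14}$, $K_{18}$, $K_{22}$, $K_{26}$ of the Eisenstein integers, the groups $K_{10}$, $K_{14}$, $K_{18}$ of the Gaussian integers, and $K_{10}$ of all five Euclidean imaginary quadratic rings. This amounts to proving, for all primes at once, the vanishing of certain even components of cyclotomic class groups. We show that a non-zero component gives rise to an irreducible four-dimensional symplectic Galois representation, and we prove that this representation is automorphic although its reduction is triangular. It then provides an algebraic modular form for a genus of lattices of rank six, which the invariant theory of Weyl groups excludes in small weight.
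\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an imaginary quadratic field of discriminant $-D$, let $\cO_K$ be its ring of integers and $\chi$ its quadratic character. The groups $K_n(\cO_K)$ of odd degree are known \cite{We05}. The groups $K_{2a}(\cO_K)$, $a\geq 1$, are finite. For $a$ even, their orders are related to those of the groups $K_{2a}(\Z)$ by the critical values $L(-a,\chi)$ \cite{Ko02}. This covers $K_4$, which has also been studied by topological means \cite{DGG+19}.

For $a$ odd, $L(s,\chi)$ vanishes at $s=-a$, and its derivative only gives the product of the order of $K_{2a}(\cO_K)$ by a Borel regulator. Let $p\nmid 2D$ be a prime and $\omega$ the Teichm\"uller character. The minus part of $K_{2a}(\cO_K)\otimes\Z_p$ is zero if and only if the $p$-class group of $K(\mu_p)$ has no component of character $\chi\omega^{-a}$. This character is even, so the problem is of Kummer-Vandiver type. For a given $p$ it is a finite computation, which Sumida-Takahashi \cite{ST07} carried out for $D<200$ and $5\leq p<200000$. The component need not vanish: for instance $379$ divides the order of $K_{122}(\Z[i])$. The difficulty is to treat all primes. For $a=1$ this was done for small $D$ by Tate \cite{Ta73}. The parallel problem over $\Z$ concerns the groups $K_{4m}(\Z)$ \cite{Ku92}; there, reduction theory has given the vanishing of $K_4(\Z)$ and $K_8(\Z)$ \cite{DEKM19}, and a doubly exponential bound on $p$ in general \cite{So99}.

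Our first result is the following. To our knowledge, none of these groups had been determined.

\begin{thm}\label{main}
The groups $K_n(\cO_K)$ are given by the following table.
$$\begin{array}{c|ccccc}
\cO_K&K_{10}&K_{14}&K_{18}&K_{22}&K_{26}\\ \hline
\Z[(1+\sqrt{-3})/2]&0&0&0&\Z/691&0\\
\Z[i]&0&0&0&&\\
\Z[(1+\sqrt{-7})/2]&\Z/2&\Z/2&&&\\
\Z[\sqrt{-2}]&0&&&&\\
\Z[(1+\sqrt{-11})/2]&0&&&&
\end{array}$$
\end{thm}

It follows from a criterion which holds for every $K$ and every odd integer $a\geq5$. We consider the following two assumptions on a prime $p$.

\medskip
$(REG)$ $p\nmid D$, $p>2a+5$, and $p$ does not divide the numerator of any of the rational numbers $L(-2,\chi)$, $L(1-a,\chi)$, $\zeta(2-a)$, $\zeta(-2-a)$.

\medskip
$(NV)$ The minus part of $K_{2a}(\cO_K)\otimes\Z_p$ is non-zero.
\medskip

Let $N_K$ be the even lattice $\cO_K$ with the form $\Tr(x\overline y)$. Let $\mathcal G_D$ be the genus of the orthogonal complement of $N_K$ in the root lattice $\mathsf E_8$; it consists of positive definite even lattices of rank $6$ and determinant $D$. Let $V_a$ be the irreducible representation of $\SO(6)$ of highest weight $(a-2,1,0)$. We prove (Theorem \ref{aut} and Proposition \ref{transfer} in the text):

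\begin{thm}\label{crit}
Let $a\geq5$ be odd. Assume $(REG)$ and $(NV)$. Then,

1) there is a self-dual cuspidal representation of $\GL_4$ over $\Q$, unramified outside $D$, whose $p$-adic Galois representation, suitably twisted, has Hodge-Tate weights $0,2,a,a+2$ and semisimplified reduction $1\oplus\chi\omega^2\oplus\chi\omega^a\oplus\omega^{a+2}$;

2) there is a lattice $L\in\mathcal G_D$ such that $\SO(L)$ fixes a non-zero vector of $V_a$.
\end{thm}

Note that the second conclusion does not involve $p$. For $D=3,4,7$, the lattice $L$ is $\mathsf E_6$, $\mathsf D_6$, $\mathsf A_6$ respectively, and the ranges in Theorem \ref{main} are read off from the degrees of the Weyl groups.

The proof has three steps. In Section \ref{lift}, a class in the even component and a class of character $\omega^{a-2}$ are used to construct an irreducible representation with values in $\GSp_4$. The point is a count of equations, which succeeds because the first character is even. Sections \ref{hida} and \ref{conn} prove automorphy. The residual constituents are not self-dual, so the theorems of \cite{Th15} and \cite{ANT20} do not apply. We follow the strategy of Skinner and Wiles \cite{SW99}, based on connectedness and on Washington's theorem. We patch at one-dimensional primes as in Pan \cite{Pan22} and Newton-Thorne \cite{NT23}, and, as in \cite{Pan22}, we pass from one residual extension to another (see \cite{DT26} for recent work in rank two). Here this passage is achieved by moving the ordinary flags; it links our representation to the symmetric cube of a modular form. In Section \ref{lattices} we transfer to $\SO(6)$.

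\medskip
\noindent{\bf Comments:}

1) The method does not reach $K_6$: for $a=3$ the auxiliary class would have to be a unit of $\Z$ of infinite order. We make no claim about the blank entries of the table.

2) Statement 2) of Theorem \ref{crit} relies on Arthur's classification \cite{Ar13}, through \cite{Tai19}. In Theorem \ref{main}, the primes $p\geq5$ excluded by $(REG)$, all at most $3617$, are dealt with by the computations of \cite{ST07}.

\section{Notations and known results}\label{known}

Let $\epsilon$ be the $p$-adic cyclotomic character, of Hodge-Tate weight $1$. We also write $\omega$ for its reduction, and $h^i=\dim H^i$. By a \emph{coefficient ring} we mean the valuation ring $A$ of a finite extension $\bK$ of $\Q_p$ or of $\F_p((X))$, and $\varpi$ is a uniformizer. For every prime $p$ and $a\geq1$, the Quillen-Lichtenbaum conjecture, now a theorem (see \cite{We05}), gives an isomorphism of finite groups
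\begin{equation}\label{QL}
K_{2a}(\cO_K)\otimes\Z_p\cong H^2(\cO_K[1/p],\Z_p(a+1)).
\end{equation}
Until the end of Section \ref{subtransfer}, we fix an odd $a\geq5$ and we assume $(REG)$ and $(NV)$.

Let $\Delta=\Gal(K(\mu_p)/\Q)$ and let $G$ be the Galois group over $\Q$ of the maximal pro-$p$ extension of $K(\mu_p)$ unramified outside $p$. For a character $\psi\colon\Delta\to\F_p^\times$, let $H^1_0(\psi)\subset H^1(G,\psi)$ be the subspace of classes trivial at $p$.

\begin{lem}\label{cft}
1) $h^1(G,\psi)-h^2(G,\psi)$ equals $1$ if $\psi$ is odd or trivial, and $0$ otherwise. Moreover $h^1(G,\F_p)=1$.

2) $H^1(G,\chi\omega^a)=0$, and $H^1_0(\psi)=0$ for $\psi=\chi\omega^{-2},\ \omega^{2-a},\ \omega^{-2-a}$.

3) $H^1_0(\chi\omega^{-a})\neq0$, and $p$ divides $B_{1,\chi\omega^{-a-1}}$.

4) No non-zero class of $H^1(G,\Q_p(\chi\epsilon^{-a}))$ is trivial at $p$.
\end{lem}

\begin{proof}
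Statement 1) follows from Tate's Euler characteristic formula and the Kronecker-Weber theorem. If $\psi\neq\omega$ on inertia at $p$, then $H^2(G,\psi)$ is dual to $H^1_0(\omega\psi^{-1})$ by Poitou-Tate duality. If $\psi\neq\omega^{-1}$ is odd and $H^1_0(\psi^{-1})\neq0$, then $p\mid B_{1,\psi}$ by Stickelberger's theorem. Together with the Kummer congruences $-B_{1,\chi^i\omega^j}\equiv L(-j,\chi^i)$, this gives 2). By \eqref{QL} and $(NV)$, we have $H^2(G,\chi\omega^{a+1})\neq0$, hence $H^1_0(\chi\omega^{-a})\neq0$. By 1), $H^2(G,\chi\omega^{-a})\neq0$, hence $H^1_0(\chi\omega^{a+1})\neq0$. This gives 3). Finally, 4) follows by duality from the finiteness of \eqref{QL}.
\end{proof}

We shall use Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2} in the following form. Let $R$ be the quotient of a complete regular local ring of dimension $n$ by $r$ equations. If the irreducible components of $\Spec R$ are divided into two non-empty families, the two unions meet in dimension at least $n-r-1$.

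\section{A symplectic lifting}\label{lift}

Let $e_1,\ldots,e_4$ be a symplectic basis, $e_i$ being paired with $e_{5-i}$. Let $T\subset\GSp_4$ be the diagonal torus and $B$ the stabilizer of the flag $\langle e_4\rangle\subset\langle e_4,e_3\rangle$. Its simple roots are $\alpha$, whose root space sends $e_1$ to $e_2$ and $e_3$ to $e_4$, and $\beta$, whose root space sends $e_2$ to $e_3$. Let $B_1$ be the stabilizer of $\langle e_1\rangle\subset\langle e_1,e_3\rangle$. Its simple roots are $-\alpha-\beta$ and $\beta$. We put
$$\tau=\diag(1,\ \chi\epsilon^2,\ \chi\epsilon^a,\ \epsilon^{a+2}).$$
On the roots $\alpha,\beta,\alpha+\beta,2\alpha+\beta$, the reduction $\overline\tau$ gives the characters $\chi\omega^2,\omega^{a-2},\chi\omega^a,\omega^{a+2}$. Only the third is even. By $(REG)$, the eight root characters have distinct restrictions to inertia at $p$, all different from $1$ and $\omega$.

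\begin{pro}\label{exist}
There exist a coefficient ring $A$ and a continuous representation $\rho\colon G\to\GSp_4(A)$ of multiplier $\epsilon^{a+2}$ such that

1) $\rho$ is absolutely irreducible over $\bK$, and agrees with $\tau$ on a lifting of $\Delta$;

2) $\rho$ sends a decomposition group $G_p$ into $B(A)$, with diagonal part $\tau$ on inertia;

3) $\rb$ takes values in $B_1$, has diagonal part $\overline\tau$, and its extension classes along the two simple roots of $B_1$ are non-zero.
\end{pro}

\begin{proof}
\emph{Step 1: a graded presentation.} Write $G=G^+\rtimes\Delta$ and $G_p=G_p^+\rtimes\Delta_p$, with $G^+$, $G_p^+$ pro-$p$ and $\Delta_p\subset\Delta$. Consider the ring classifying the liftings of $\overline\tau$ of multiplier $\epsilon^{a+2}$ which agree with $\tau$ on $\Delta$ and satisfy 2). The torus $T$ acts on it by conjugation. We present it following Boston \cite{Bo91}.

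The group $G^+$ has a minimal presentation whose generators and relations are eigenvectors for $\Delta$: they satisfy $\delta g\delta^{-1}=g^{\psi(\delta)}$, where $\psi$ is lifted to $\Z_p^\times$. There are $h^1(G,\psi)$ generators and $h^2(G,\psi)$ relations of character $\psi$. A lifting sends an eigenvector (for $\Delta$ or $\Delta_p$) into $T$ if $\psi=1$, into a root group if $\psi$ is the character of that root, and to $1$ otherwise. Indeed, these subgroups give a smooth family of liftings for $\Z_p(\psi)\rtimes\Delta$ which has the whole tangent space.

The group $G_p^+$ is generated by eigenvectors, one for each root character. Hence condition 2) consists of one equation for each negative root of $B$ and two equations of weight zero. By Lemma \ref{cft}, there are no variables of weight $\alpha+\beta$, and no global relations of weight $\alpha+\beta$, $0$, $-\alpha$, $-\beta$ or $-2\alpha-\beta$. By the same lemma, the five local equations having one of the last four weights eliminate all the variables of these weights. Our ring is therefore the quotient of $R=\Z_p[[x,y,z,z']]$ by homogeneous equations, where $x,y,z,z'$ are vectors of variables:
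$$\begin{array}{c|cccc}
&x&y&z&z'\\ \hline
\text{weight}&-\alpha-\beta&\beta&\alpha&2\alpha+\beta\\
\text{number of variables}&m&r+1&r'+1&r''+1\\
\text{number of equations}&m+1&r&r'&r''
\end{array}$$
Let $R_\bullet$ be the direct sum of the weight spaces of $R$. Its weight zero part $R_0$ is topologically generated by the monomials $x_iy_jz_k$ and $x_ix_{i'}y_jz'_k$. The weight spaces for $-\alpha-\beta$ and $\beta$ are spanned over $R_0$ by the $x_i$ and by the $y_j$ respectively. So the first two groups of equations read $\Theta x=0$ and $\Theta'y=0$, for matrices $\Theta,\Theta'$ over $R_0$. Modulo the maximal ideal, $\Theta'$ vanishes and $\Theta$ has kernel $H^1_0(\chi\omega^{-a})\neq0$.

\emph{Step 2: a solution with $x$ and $y$ primitive.} We replace $\Theta,\Theta'$ by $\Theta+U,\Theta'+U'$, where $U,U'$ are matrices of new variables, $\nu$ in number. Over $\Spec R_0[[U,U']]$, let $\mathcal V$ be the quotient by $T$ of the locus $x\neq0,\ y\neq0$ in the base change of $\Spec R_\bullet$. It is covered by the charts $x_i=y_j=1$, on which $z$ and $z'$ are given by elements of $R_0$. Hence $\mathcal V$ is closed in $\bP^{m-1}\times\bP^r\times\Spec R_0[[U,U']]$, and its projection to $\Spec R_0[[U,U']]$ is proper. This projection is an immersion outside the locus $z=z'=0$. At its closed points, $\mathcal V$ is regular of dimension $\nu+m+r+r'+r''+2$.

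Let $\mathcal Z\subset\mathcal V$ be defined by the modified equations. It is not empty, by the end of Step 1, and all its components have dimension at least $\nu+1$. On the locus $z=z'=0$, the first $m+1+r$ equations can be solved for entries of $U$ and $U'$. So this part of $\mathcal Z$ has dimension at most
$$1+\nu+(m-1+r)-(m+1+r)=\nu-1.$$
Therefore the image of $\mathcal Z$ in $\Spec R_0[[U,U']]$, which is closed, has dimension at least $\nu+1$. Its intersection with $U=U'=0$ contains a one-dimensional prime of $R_0$. By properness, we obtain above this prime a solution $R_\bullet\to A$ of the original equations, local on $R_0$, with $x$ and $y$ non-zero modulo $\varpi$. Necessarily $z\equiv z'\equiv0$ modulo $\varpi$.

The matrix coefficients of the universal lifting are homogeneous, so any such solution defines a continuous representation $\rho$ satisfying 2). Suppose that $z=z'=0$. Then $R_0\to A$ factors through $\Z_p$, so that $A$ has characteristic zero. Replacing $y$ by $0$, we get another solution, which is a non-split extension contradicting Lemma \ref{cft}, 4). Thus $(z,z')\neq0$.

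A homogeneous element whose weight is not in the cone spanned by $-\alpha-\beta$ and $\beta$ lies in the ideal $(z,z')$. This gives 3), the two classes being the reductions of $x$ and $y$. A $G$-stable subspace is $\Delta$-stable, hence spanned by basis vectors. The root elements given by $x$ and $y$ lead from $e_4$ to $e_2$, then to $e_3$, then to $e_1$. Those given by $z$ or $z'$ lead back to $e_4$, from $e_1$ through $e_2$ and $e_3$, or directly. This gives 1).
\end{proof}

We shall see in Section \ref{end} that $A$ has characteristic zero.

\section{Hida families and patching}\label{hida}

\subsection{The auxiliary fields}

Choose distinct primes $q_1,\ldots,q_5\equiv3\pmod 4$, prime to $Dp$, such that $p$ splits in each $\Q(\sqrt{-q_i})$. Let $F_0$ be generated by the maximal real subfield of $K(\mu_p,\sqrt{-q_1})$ and by $\sqrt{q_2q_3},\sqrt{q_2q_4},\sqrt{q_2q_5}$. Fix an odd prime $\ell\neq p$. Let $F$ be a layer of the cyclotomic $\Z_\ell$-extension of $F_0$, and put
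$$F'=F(\mu_p)=FK,\qquad E=F(\sqrt{-q_2}).$$
These are distinct quadratic CM extensions of $F$, abelian over $\Q$, unramified over $F$ at all finite places and split above $p$. Let $d=[F:\Q]$, let $s\geq5$ be the number of places $v\mid p$ of $F$, and $f=d/s$ their degree. As $F$ goes up the tower, $s$ is bounded and $f$ tends to infinity. By Washington's theorem \cite{Wa78}, the $p$-part of the class number of $F'$ is bounded. The letter $C$ will denote constants independent of the layer.

Let $\Gamma$, resp.\ $\Gamma'$, be the Galois group over $F$ of the maximal pro-$p$ extension of $EF'$, resp.\ $F'$, unramified outside $p$. Let $\Gamma_E\subset\Gamma$ be the subgroup fixing $E$; it surjects onto $\Gamma'$. Let $c$ be a complex conjugation. For $v\mid p$, we choose a map from $G_v=\Gal(\overline F_v/F_v)$ onto a decomposition group, and we write $I_v$ for inertia.

\begin{de}
A flagged representation is a homomorphism $\Gamma'\to\GSp_4$ of multiplier $\epsilon^{-3}$ and residual trace $2+2\omega$, with a $G_v$-stable full symplectic flag for each $v\mid p$, whose graded characters $\psi_{v,1},\ldots,\psi_{v,4}$ are trivial on the roots of unity of $F_v$. Here $\psi_{v,1}$ is the character of the line.
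\end{de}

Let $P$ be the complete noetherian local ring \cite{Ch14} classifying the following data $(t,\psi)$. First, $t$ is a four-dimensional pseudocharacter of $\Gamma_E$ lifting $2+2\omega$, with $t(c\gamma c)=\epsilon^{-3}(\gamma)t(\gamma^{-1})$. Next, the $\psi_{v,i}$ are characters of $G_v$, residually trivial and trivial on roots of unity. We require, for $\gamma\in\Gamma_E$ and $g_i\in G_v$,
\begin{equation}\label{ord}
t|_{G_v}=\sum_i\psi_{v,i},\qquad t\bigl(\gamma\,(g_1-\psi_{v,1}(g_1))\cdots(g_4-\psi_{v,4}(g_4))\bigr)=0.
\end{equation}
The characters $\psi_{v,i}\epsilon^{i-1}$ make $P$ an algebra over the Iwasawa algebra $\Lambda$ of $\prod_v(\cO_{F_v}^\times/\text{torsion})^4$, a power series ring in $4d$ variables over $\Z_p$. A flagged representation defines a point of $\Spec P$.

\subsection{Hecke modules}

Let $\mathbf U$ be the unitary group in four variables for $E/F$ which is compact at infinity and quasi-split at all finite places. A Taylor-Wiles set of level $N$ is a set $Q=\{w_1,\ldots,w_n\}$ of places of $F$, split in $E$, of norm congruent to $1$ modulo $p^{2N}$. We choose a Frobenius lift $\phi_j$ and a generator $\tau_j$ of tame inertia at $w_j$. Let $\Gamma_Q$ be defined as $\Gamma$, allowing ramification at $Q$. Let $P_Q$ classify the data $(t,\psi)$ for $\Gamma_Q$, together with elements $X_{j,i},Y_{j,i}\equiv1$ such that
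\begin{equation}\label{tw}
t(\phi_j^k\tau_j^l)=\sum_{i=1}^4X_{j,i}^kY_{j,i}^l\qquad(k,l\in\Z).
\end{equation}

Let $\mathcal K_Q$ be the following compact group. Outside $p$ and $Q$, it is hyperspecial. At $v\mid p$, it consists of the integral upper triangular matrices whose diagonal entries are roots of unity. At $w_j$, it is the kernel of the diagonal map from the Iwahori subgroup onto $(\Z/p^N)^4$. Let $M_Q$ be the ordinary part of the module of $\Z_p$-valued measures on $\mathbf U(F)\backslash\mathbf U(\mathbb A_F^\infty)/\mathcal K_Q$, localized at the residual data above, and let $M=M_\emptyset$. We use the following standard facts. See \cite[\S\S2, 3.1]{Ge19} for Hida theory, \cite{La11} for base change, and \cite[\S3]{NT23} for the operators at $Q$.

\medskip
$(H1)$ For $N$ large, $M_Q$ is finite free over $\Lambda[(\Z/p^N)^{4n}]$, and its module of coinvariants under $(\Z/p^N)^{4n}$ is the analogous module of Iwahori level at $Q$.

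\medskip
$(H2)$ $P_Q$ acts $\Lambda$-linearly on $M_Q$ by Hecke operators. The $Y_{j,i}$ act as generators of $(\Z/p^N)^{4n}$. At Iwahori level, the $X_{j,i}$ act as Bernstein's generators, up to powers of the norm of $w_j$.

\medskip
$(H3)$ Consider a $\overline\Q_p$-point of $P$ with irreducible representation, such that $\psi_{v,i}=\epsilon^{k_i}$ on $I_v$, for integers $k_1>\dots>k_4$. If it lies in the support of $M$, its representation comes from a regular algebraic conjugate self-dual cuspidal representation of $\GL_4$ over $E$. The converse holds if this cuspidal representation is everywhere unramified.
\medskip

The references assume that the level is neat, in order to obtain freeness. We do not need this. The stabilizers of double cosets are finite groups of bounded order, so for $N$ large they have trivial image in $\prod_v(\cO_{F_v}^\times/\text{torsion})^4\times(\Z/p^N)^{4n}$. This group thus acts freely, and the module of measures is projective. The other assertions follow by passing to a neat subgroup of finite index.

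A point of $\Spec P$ is called \emph{automorphic} if it lies in the support of $M$. This support is closed and finite over $\Lambda$.

\subsection{Patching at a one-dimensional prime}

Let $\varrho$ be a flagged representation over a coefficient ring $A$. We consider the assumptions

\medskip
$(DIST)$ For $v\mid p$ and $i<j$, the quotient $\psi_{v,i}/\psi_{v,j}$ is neither $1$ nor $\epsilon$.

\medskip
$(BIG)$ The identity component $H$ of the Zariski closure of $\varrho(\Ker\epsilon)$ is absolutely irreducible and contains an element with distinct eigenvalues.
\medskip

Let $\Ad=\mathfrak{gl}_4(A)$, on which $\Gamma_E$ acts by conjugation and $c$ by $X\mapsto-\varrho(c)X^*\varrho(c)^{-1}$, where $*$ is the symplectic adjoint. This $\Gamma$-module is self-dual, and its $c$-invariants have rank $6$. Call $\gamma\in\Gamma_E\cap\Ker\epsilon$ regular if $\varrho(\gamma)$ has distinct eigenvalues.

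\begin{lem}\label{kill}
Assume $(BIG)$. There are regular elements $\gamma_1,\ldots,\gamma_n$ such that the evaluation map $H^1(\Gamma,\Ad_\bK(1))\to\bigoplus_j\Ad_\bK/(\gamma_j-1)$ is injective.
\end{lem}

\begin{proof}
The source is finite-dimensional. So it is enough to show that a cocycle $\kappa$ with $\kappa(\gamma)\in(\gamma-1)\Ad_\bK$ for all regular $\gamma$ is a coboundary. We have $\Tr(\kappa(\gamma)\varrho(\gamma))=0$ for these $\gamma$. Let $\Gamma^\circ\subset\Gamma_E\cap\Ker\epsilon$ be the inverse image of $H$. Each component of the Zariski closure of $(\kappa,\varrho)(\Gamma^\circ)$ in $\mathfrak{gl}_4\rtimes H$ surjects onto $H$, so regular elements are dense in this closure. Hence the identity holds on all of $\Gamma^\circ$. The first order deformation of $\varrho|_{\Gamma^\circ}$ defined by $\kappa$ has therefore constant trace, and it is trivial by Carayol's lemma. Thus the class of $\kappa$ comes from $H^1(\Gamma/\Gamma^\circ,\bK)$, the coefficients being the scalar matrices. The generator of $\Gal(E/F)$ lifts to a central element of $\Gamma/\Gamma^\circ$, namely one which comes from $\Ker(\Gamma\to\Gamma')$. It acts by $-1$, so this cohomology group vanishes.
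\end{proof}

\begin{thm}\label{patch}
Assume $(DIST)$ and $(BIG)$, and that the prime $\p$ of $P$ defined by $\varrho$ is automorphic. Then every prime of $P$ contained in $\p$ is automorphic.
\end{thm}

\begin{proof}
Choose $\gamma_1,\ldots,\gamma_n$ as in Lemma \ref{kill}, and enlarge $A$ so that it contains their eigenvalues. By Chebotarev's theorem, there are Taylor-Wiles sets $Q_N$ of level $N$ whose elements $\phi_j$ converge to the $\gamma_j$ in $\Gamma$. Fix a non-principal ultrafilter $\mathcal U$ on the set of levels.

\emph{Step 1: the ring.} The pro-$p$ groups $\Ker(\Gamma_{Q_N}\to\Gal(EF'/F))$ have a bounded number of generators. Hence the quotient of $\Gamma_{Q_N}$ by the $k$-th term of their Frattini series has bounded order. Let $\Gamma_\infty$ be the projective limit over $k$ of the ultraproducts of these quotients. It is topologically finitely generated. It comes with maps $G_v\to\Gamma_\infty\to\Gamma$ and with elements $c,\phi_j,\tau_j$. Let $P_\infty$ be defined for $\Gamma_\infty$ as $P_Q$ was for $\Gamma_Q$. Cocycles and pseudocharacters with values in a given finite module or ring factor through one of the above quotients, with $k$ independent of $N$. So they are the same for $\Gamma_\infty$ and for $\mathcal U$-almost all $\Gamma_{Q_N}$. In particular, $P_\infty$ is the completion of the local ring $P^*=\prod_{\mathcal U}P_{Q_N}$.

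Put $S=\Lambda[[Y_{j,i}-1]]$ and $\fa=(Y_{j,i}-1)$. Let $P'$ be the finite free $P$-algebra obtained by adjoining ordered roots $X_{j,i}$ of the characteristic polynomials of the $\gamma_j$. It is a quotient of $P_\infty/\fa$. Ordering the eigenvalues of the $\varrho(\gamma_j)$, we get a map $P_\infty\to P'\to A$, with kernel $\fP$. The element $\fd=\prod_j\prod_{i\neq i'}(X_{j,i}-X_{j,i'})$ is not in $\fP$. Let $\widehat P$ be the completion of $(P_\infty)_\fP$.

\emph{Step 2: the module.} By $(H1)$, the $P^*$-module
$$M_\infty=\varprojlim_k\ \prod\nolimits_{\mathcal U}M_{Q_N}/\m_S^k$$
is flat over $S$. It need not be finitely generated. As the norms of the $w_j$ tend to $1$, the Iwahori Hecke algebras give an action of $\mathcal B\rtimes\mathfrak S_4^n$ on $M_\infty/\fa$, where $\mathcal B=\Z_p[X_{j,i}^{\pm1}]$. The image of the averaging idempotent $e$ of $\mathfrak S_4^n$ is $M$. Now $\mathcal B[1/\fd]$ is a Galois extension of its ring of invariants. By Galois descent,
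\begin{equation}\label{desc}
(M_\infty/\fa)[1/\fd]=(P'\otimes_PM)[1/\fd],
\end{equation}
and $\fd^b\in\mathcal Be\mathcal B$ for some $b$. Thus $\fd^b(M_\infty/\fa)$ lies in $\mathcal BM$, which is finite over $\Lambda$. By induction, $\fd^{bk}(M_\infty/\fa^k)$ is finite over $S$ for all $k$. The action of $P^*$ on it then extends to $P_\infty$. We may therefore form
$$\widehat M=\varprojlim_k\ (M_\infty/\fa^k)[1/\fd]\otimes_{P_\infty}\widehat P.$$
This is a finitely generated $\widehat P$-module, non-zero by \eqref{desc}, and flat over $S$ by the local criterion. Since $S/(\fP\cap S)$ has dimension at most one, the depth of $\widehat M$ is at least $4d+4n$.

\emph{Step 3: the tangent space.} We claim that $\widehat P$ has embedding dimension at most $4d+4n$. Write $P_\infty$ as a quotient of a power series ring in $h$ variables over $\Z_p$. The localization of that ring at $\fP$ is regular of dimension $h$, and equations with independent gradients at $\fP$ are part of a regular system of parameters. So it suffices to bound the dimension of the space of continuous derivations $P_\infty\to\bK$.

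A derivation gives data $(\widetilde t,\widetilde\psi,\widetilde X,\widetilde Y)$ over the dual numbers. As $\varrho$ is absolutely irreducible, $\widetilde t$ is the trace of a deformation $\widetilde\varrho$. Being conjugate self-dual, it has a class in $H^1(\Gamma_\infty,\Ad_\bK)$. Choose $g_0\in\bK[G_v]$ such that the $\psi_{v,i}(g_0)$ are distinct. Apply \eqref{ord} with all the $g_i$ but one equal to $g_0$. It shows that the eigenlines of $\widetilde\varrho(g_0)$ define a $G_v$-stable flag, with characters $\widetilde\psi_{v,i}$. So the class determines $\widetilde\psi$, and it determines $\widetilde X,\widetilde Y$ by \eqref{tw}. Its restriction to $G_v$ lies in the space $\cL_v$ of classes of cocycles which preserve the flag and whose diagonal part kills the roots of unity. The derivations thus embed into the Selmer group $\Sel\subset H^1(\Gamma_\infty,\Ad_\bK)$ defined by the $\cL_v$.

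By $(DIST)$, the strictly triangular matrices have no $H^2$ for $G_v$, so they give a space of cocycles of dimension $6(f+1)$. The diagonal contributes at most $4(f+1)$. Subtracting the coboundaries, we find
$$\dim\cL_v-h^0(G_v,\Ad_\bK)\leq10f.$$
Let $\Sel_{N,k}\subset H^1(\Gamma_{Q_N},\Ad/\varpi^k)$ be defined at $v\mid p$ by the reductions of the integral cocycles whose class lies in $\cL_v$, with no condition at $Q_N$. Reduction of cocycles and Step 1 show that its length is at least $k\dim\Sel$ for almost all $N$. We use the Greenberg-Wiles formula, with $N$ large in terms of $k$. The dual Selmer group lies in the kernel of
$$H^1(\Gamma,\Ad(1)/\varpi^k)\to\bigoplus_j\Ad/(\varpi^k,\gamma_j-1).$$
This kernel has length bounded in $k$, by Lemma \ref{kill} and the finite generation of $H^1$ and $H^2$ of $\Gamma$ in $\Ad(1)$. The global $H^0$'s are bounded too. Up to bounded terms, the places above $p$ contribute at most $10dk$, those of $Q_N$ contribute $4nk$, and the real places $-6dk$. Letting $k$ grow, we obtain $\dim\Sel\leq4d+4n$, as claimed.

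It follows that $\widehat P$ is regular and, by the Auslander-Buchsbaum formula, that $\widehat M$ is free. By \eqref{desc}, $P'\otimes_PM$ has full support in $\Spec P'_\fP$. As $P_\p\to P'_\fP$ is faithfully flat, $M_\p$ has full support.
\end{proof}

\section{Automorphy of the lifting}\label{conn}

\subsection{The scheme of flagged representations}

The representations of $\Gamma_E$ over $P$-algebras with pseudocharacter $t$, factoring through the Cayley-Hamilton quotient of $P[[\Gamma_E]]$, form a scheme of finite type over $P$. For the universal pseudodeformation ring, the completed local rings of this scheme at points with finite residue field are the lifting rings (\cite[\S3]{WE18}, \cite[\S3]{BIP23}). Adding the flags and imposing closed conditions, we obtain a scheme $\cX$ of finite type over $P$ which classifies flagged representations. If $\xi=(\overline\varrho,\text{flags})$ is a point with values in $\overline\F_p$, then $\widehat\cO_{\cX,\xi}$ classifies its flagged liftings. An irreducible component of $\cX$ is called automorphic if it maps into the support of $M$.

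Let $\g=\mathfrak{sp}_4(\overline\F_p)$. Let $\fb_v\subset\g$ be the stabilizer of the flag at $v$, and $\g_W$ the stabilizer of a subspace $W$. If $W$ is stable under $\overline\varrho$, we put
$$z(\xi,W)=\dim\{\kappa\in Z^1(\Gamma',\g_W)\ :\ \kappa(G_v)\subset\fb_v\text{ for all }v\mid p\}.$$

\begin{lem}\label{bound}
Fix a $\Gamma'$-stable filtration of $\g_W$ whose graded pieces are $1$ or $\omega$. Let $n_v$ be the number of pieces of type $\omega$ to which $\g_W\cap\fb_v$ contributes. Then $z(\xi,W)\leq f\sum_vn_v+C$.
\end{lem}

\begin{proof}
The classes of $H^1(\Gamma',\omega)$ which are trivial above $p$ embed into the dual of the class group of $F'$, so they form a space of dimension at most $C$. By the Greenberg-Wiles formula, $h^1(\Gamma',\F_p)$ exceeds this dimension by $1+s$. Moreover $h^1(G_v,\F_p)=f+2$. We conclude by d\'evissage: a cocycle with values in one step of the filtration projects to a cocycle in the graded piece, and this cocycle vanishes on $G_v$ if $\g_W\cap\fb_v$ does not contribute to that piece.
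\end{proof}

\begin{de}
The point $\xi$ is good if

$(G1)$ $z(\xi,W)\leq2d-f/2$ for each non-zero isotropic $\overline\varrho$-stable subspace $W$;

$(G2)$ an endomorphism which commutes with $\overline\varrho(G_{F'})$ and preserves all the flags is scalar.
\end{de}

In an algebraic family over $\overline\F_p$, goodness is an open condition. Indeed, the dimensions involved are those of kernels of linear maps, and the variety of isotropic subspaces is proper. From now on, $F$ is a sufficiently high layer.

\begin{pro}\label{local}
Let $\xi$ be a good point. If one irreducible component of $\cX$ through $\xi$ is automorphic, then all are.
\end{pro}

\begin{proof}
Complex conjugation has a six-dimensional $(-1)$-eigenspace on $\g$. So the symplectic lifting ring of $\overline\varrho$ has a presentation in which the variables outnumber the relations by $6d+10$. The pro-$p$ quotient of $G_v$ has $f+2$ generators. The flag at $v$ thus adds $4$ variables and at most $4(f+2)+4$ equations. Hence $\widehat\cO_{\cX,\xi}$ has a presentation in which the excess is at least $2d-C$.

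Suppose the proposition is false. By the connectedness theorem, an automorphic and a non-automorphic component both contain an irreducible closed subset $\mathcal Y$ of characteristic $p$, passing through $\xi$, with $\dim\cO_{\mathcal Y,\xi}\geq2d-C$. Let $\varrho_{\mathcal Y}$ be the representation at a geometric generic point of $\mathcal Y$.

We claim that $\varrho_{\mathcal Y}$ has no non-zero stable isotropic subspace. The scheme of such subspaces is projective over $\cX$. Take its local ring at a point $(\xi,W)$, reduce modulo $p$, and fix the subspace and the flags; this takes at most $C$ equations. The tangent space of the quotient has dimension at most $z(\xi,W)$. So the image of this scheme has dimension at most $2d-f/2+C$ at $\xi$, and cannot contain $\mathcal Y$.

Therefore $\varrho_{\mathcal Y}$ is semisimple, and it is determined up to conjugation by its trace. The generic fibre of $\mathcal Y$ over its image in $\Spec P$ then has dimension at most $16+4s$. The closure of this image has dimension at least $2d-C$, and it is finite over $\Lambda$. Its weights satisfy $\psi_{v,1}\psi_{v,4}=\psi_{v,2}\psi_{v,3}=1$, which defines a closed subset of $\Spec\Lambda/p$ of dimension $2d$. There, an equality $\psi_{v,i}=\psi_{v,j}$ on $I_v\cap\Ker\epsilon$, with $i\ne j$, has codimension $f-1$. Hence, at the generic point of $\mathcal Y$:

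(i) for each $v$, the $\psi_{v,i}$ are distinct on $I_v\cap\Ker\epsilon$.

\noindent An endomorphism commuting with $G_{F'}$ must then preserve the flags. It is scalar by $(G2)$ and semicontinuity. By semisimplicity:

(ii) the restriction to $G_{F'}$ is absolutely irreducible.

These conditions are open. So they hold at a point $\varrho$ of $\mathcal Y$ with values in a coefficient ring of characteristic $p$. Since $\omega$ is trivial on $G_v$, (i) implies $(DIST)$. The characters $\psi_{v,i}/\psi_{v,j}$ take values in the torsion-free group $1+\varpi A$. So (i) provides an element of $\Ker\epsilon$ all of whose positive powers have distinct eigenvalues, and $H$ contains one of these powers. By (ii) and Clifford's theorem, the irreducible constituents under $H$, which are distinct, are permuted transitively by the pro-$p$ group $\varrho(G_{F'})$. As $p>4$, there is only one. Thus $(BIG)$ holds. By Theorem \ref{patch}, all components of $\cX$ through $\varrho$ are automorphic, a contradiction.
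\end{proof}

\subsection{Two good points}

Let $\rho$ be given by Proposition \ref{exist}. Then $\rho_1=\rho|_{G_F}\otimes\epsilon^{-(a+5)/2}$ is a flagged representation. Let $\xi_1$ be its reduction.

By Lemma \ref{cft}, 3), the Eisenstein series of weight $p-1-a$, level $D$ and character $\chi$ is cuspidal modulo $p$. It is therefore congruent to an ordinary cuspidal eigenform (\cite{Ri76}, \cite[\S4]{Wi90}). Moving to weight $4$ in a Hida family, we obtain an ordinary newform $g$ of level $Dp$ and primitive character $\chi\omega^{-a-4}$, with
$$\rb_g^{\,ss}=1\oplus\chi\omega^{-a-1}.$$
The character $\chi\omega^{-a-1}$ is not quadratic, so $g$ has no complex multiplication. By Ribet's lemma we choose a lattice whose reduction is not split and has a trivial subrepresentation. This reduction is split at $p$ by the ordinary line. The nebentypus is trivial on $G_F$, and $g$ becomes everywhere unramified over $F$. So $\rho_0=\Sym^3\rho_g|_{G_F}\otimes\epsilon^{-6}$ is a flagged representation. Let $\xi_0$ be its reduction.

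\begin{lem}\label{start}
The points $\xi_0$ and $\xi_1$ are good, and $\xi_0$ lies on an automorphic component.
\end{lem}

\begin{proof}
By \cite{KS02}, solvable base change and $(H3)$, the point $\rho_0$ is automorphic. It satisfies $(DIST)$ because its weights differ by multiples of $3$. It satisfies $(BIG)$, with $H=\Sym^3\mathrm{SL}_2$, by Ribet's open image theorem. Theorem \ref{patch} gives the last assertion.

Let $B_0$ be the Borel subgroup opposite to $B$. For $i=0,1$, in a suitable basis, $\rb_i$ extends to a representation of $G_\Q$ with values in $B_i$, and its flags are translates of the flag of $B$ by elements of $B_i$. Its superdiagonal classes are non-zero and belong to non-trivial characters. They remain non-zero over the abelian field $F'$. Hence the span of $\rb_i(G_{F'})$ contains a regular nilpotent matrix, triangular for $B_i$.

In particular, $W$ can only be the line or the plane fixed by $B_i$. In both cases the odd roots of $B$ are $\alpha,\beta,2\alpha+\beta$, and exactly one of them lies in $\g_W$. It is $\alpha$ if $W=\langle e_1,e_2\rangle$, and $\beta$ if $W=\langle e_1\rangle$ or $\langle e_1,e_3\rangle$. We filter $\g_W$ by $B_i$-stable subspaces. Lemma \ref{bound} gives $z(\xi_i,W)\leq d+C$, whence $(G1)$.

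For $(G2)$, we may conjugate so that one of the flags is that of $B$. A non-scalar endomorphism commuting with $\rb_i(G_{F'})$ is a polynomial in the regular nilpotent. So one of its three superdiagonals has only non-zero entries. But a matrix which preserves the flags of $B$ and $B_i$ has at most one non-zero entry off the diagonal, in the middle of the first superdiagonal.
\end{proof}

\subsection{Moving the flags}

Let $V^+=\langle e_1,e_3\rangle$ and $V^-=\langle e_2,e_4\rangle$. With respect to these two Lagrangian planes, $\rb_1=\left(\begin{smallmatrix}\sigma&*\\0&\sigma'\end{smallmatrix}\right)$. The only root common to $B$ and $B_1$ is $\beta$. Hence $\rb_1(G_v)$ consists of transvections along a vector $u_v\in V^+$, a translate of $e_3$ under $\rb(G_\Q)$, which belongs to the plane of the flag at $v$. If we conjugate the decomposition group by $G_{F'}$, the line of $u_v$ takes at least $p$ positions. We may therefore suppose that the decomposition groups were chosen so that five of these lines are distinct.

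Let $\mathcal S_v$ be the variety of symplectic flags whose plane contains $u_v$. It is a $\bP^1$-bundle over $\bP^1$. Its points are fixed by all transvections along $u_v$.

\begin{lem}\label{flags}
Take a general point of $\prod_v\mathcal S_v$. Let $\overline\varrho\colon\Gamma'\to\GSp_4(\overline\F_p)$ have multiplier $\omega$ and be trivial on the $G_v$. Assume that it preserves $V^+$ and $V^-$, with the same semisimplifications as $\sigma$ and $\sigma'$. Then $\overline\varrho$, with these flags, is a good point.
\end{lem}

\begin{proof}
The line of the flag at $v$ is a general line in $u_v^\perp$. At five places these hyperplanes are distinct, so any four of the five lines span the whole space. Only scalars preserve them, which gives $(G2)$.

Write $\g=\g^+\oplus\g^-$, where $\g^+$ preserves $V^\pm$ and $\g^-$ exchanges them. The constituents of $\g^+$ are trivial and those of $\g^-$ are $\omega$. The line at $v$ is spanned by $y^++y^-$, where $y^\pm\in V^\pm$, $\langle u_v,y^-\rangle=0$ and $\langle y^+,y^-\rangle\neq0$. The plane meets $V^-$ trivially. So $X\in\g^-$ lies in $\fb_v$ if and only if $Xu_v=0$, $Xy^+=\lambda y^-$ and $Xy^-=\lambda y^+$ for some scalar $\lambda$. It follows that $\g^-\cap\fb_v$ has dimension $2$. It is spanned by $x\mapsto\langle u_v,x\rangle u_v$ and by an element $X_v$ whose kernel in $V^+$ is the line of $u_v$.

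Let $W$ be stable and isotropic. Complex conjugation shows that $W=W^+\oplus W^-$, with $W^\pm\subset V^\pm$, and that $\g_W$ is the direct sum of its intersections with $\g^\pm$. Suppose that $\g_W$ contains $\g^-\cap\fb_v$ for all $v$. A non-zero vector of $W^-$ would pair non-trivially with some $u_v$, and then $u_v\in W$, contradicting isotropy. So $W^-=0$. Then $W^+$ is killed by all the $X_v$, hence $W=0$. Thus, for $W\neq0$, Lemma \ref{bound} (with $\g_W\cap\g^-$ as a step of the filtration) gives
$$z(\xi,W)\leq f\sum_v\dim(\g_W\cap\g^-\cap\fb_v)+C\leq2d-f+C.\qedhere$$
\end{proof}

\begin{pro}\label{link}
All irreducible components of $\cX$ through $\xi_1$ are automorphic.
\end{pro}

\begin{proof}
We define three families of flagged representations over irreducible varieties $\mathcal Y_1,\mathcal Y_2,\mathcal Y_3$. Each involves a parameter $\lambda\in\mathbb A^1$.

On $\mathcal Y_1$, the block $*$ of $\rb_1$ is multiplied by $\lambda$, and the flags vary in $\prod_v\mathcal S_v$.

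On $\mathcal Y_2$, the representation is $\sigma\oplus\sigma'$ with its extension class multiplied by $\lambda$. The $G_v$ act trivially, and the flags are arbitrary.

On $\mathcal Y_3$, the representation is $\rb_0$ with the extension class of $\rb_g$ multiplied by $\lambda$. Again the $G_v$ act trivially, and the flags are arbitrary. We conjugate this family so that it agrees with $\mathcal Y_2$ for $\lambda=0$.

By Lemma \ref{flags}, $\mathcal Y_1$ and $\mathcal Y_2$ have a good point in common, with representation $\sigma\oplus\sigma'$. So do $\mathcal Y_2$ and $\mathcal Y_3$, with representation $1^2\oplus\omega^2$. The good locus of each family is open, hence irreducible. So the union of the images of these loci in $\cX$ is connected, and it contains $\xi_0$ and $\xi_1$ by Lemma \ref{start}. It is covered by the union of the automorphic components and by the union of the other components. By Proposition \ref{local}, these two closed sets do not meet on it. The first contains $\xi_0$, so the second does not contain $\xi_1$.
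\end{proof}

\subsection{The cuspidal representation}\label{end}

\begin{thm}\label{aut}
The ring $A$ has characteristic zero and $\rho|_{G_{F'}}$ is absolutely irreducible. A Tate twist of $\rho$ is attached to a self-dual cuspidal representation $\pi$ of $\GL_4$ over $\Q$. At each prime $q$, the parameter of $\pi_q$ is
\begin{equation}\label{param}
\mu_1\oplus\chi_q\mu_2\oplus\chi_q\mu_2^{-1}\oplus\mu_1^{-1},
\end{equation}
where $\mu_1,\mu_2$ are unramified unitary characters.
\end{thm}

\begin{proof}
By Proposition \ref{link}, $\rho_1$ is automorphic. As $\rho$ is irreducible, $\rho|_{G_{F'}}$ is semisimple. Suppose that $A$ has characteristic $p$. Then $\Lambda\to A$ factors through $\F_p$. Since the support of $M$ is finite over $\Lambda$, the trace of $\rho_1$ is $2+2\omega$. So $\rho$ is trivial on $G_{F'}$, whereas $\rb$ is not.

Thus $A$ has characteristic zero, and the $\psi_{v,i}$ are distinct. Condition $(G2)$ at $\xi_1$ shows, as in Proposition \ref{local}, that $\rho|_{G_{F'}}$ is absolutely irreducible. So is $\rho|_{G_E}$, because $\Gamma_E$ surjects onto $\Gamma'$. By $(H3)$ and solvable descent \cite[Lemma 2.2.2]{BLGGT14}, we obtain $\pi$. It is tempered, and compatible with $\rho$ at all primes, including $p$ (\cite{Ca12}, \cite{Ca14}). At $q\neq p$, inertia acts through a conjugate of $\diag(1,\chi,\chi,1)$. At $p$, the representation $\rho$ is ordinary, hence semistable. No two of its slopes differ by $1$, so it is crystalline. This gives \eqref{param}.
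\end{proof}

\section{Lattices of rank six}\label{lattices}

\subsection{Transfer to the orthogonal group}\label{subtransfer}

For $L\in\mathcal G_D$ and every prime $q$, the lattice $L_q=L\otimes\Z_q$ is the sum of two hyperbolic planes and of $N_K\otimes\Z_q$ with the opposite form. So it is a maximal lattice. The special orthogonal group $\mathbf G$ of $L\otimes\Q$ is compact at infinity and quasi-split at all primes, and its discriminant character is $\chi$.

\begin{pro}\label{transfer}
There is a lattice $L\in\mathcal G_D$ such that $V_a^{\SO(L)}\neq0$.
\end{pro}

\begin{proof}
Let $I_k$ be the representation of the Weil group of $\R$ induced from $(z/\overline z)^k$. The parameter of $\pi_\infty$ is $I_{(a+2)/2}\oplus I_{(a-2)/2}$, which is not orthogonal. So $\pi$ is of symplectic type \cite[Theorems 1.4.1, 1.4.2]{Ar13}. Its exterior square, which is automorphic and compatible with parameters at all places (\cite{Ki03}, \cite{He09}), is therefore $\Pi\boxplus1$. Here $\Pi$ is a self-dual isobaric sum of unitary cuspidal representations, with archimedean parameter $I_a\oplus I_2\oplus1$.

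Let us show that $\Pi$ is cuspidal. Its archimedean parameter is a sum of distinct self-dual constituents. So each cuspidal summand of $\Pi$ is self-dual and regular algebraic up to twist, and it has a Galois representation. If there were several summands, the image of $\rho$ in $\SO_5$ would lie in $\mathrm O_1\times\mathrm O_4$ or in $\mathrm O_2\times\mathrm O_3$. Then $\rho$ would be reducible on a subgroup of index at most two in $G$. Such a subgroup contains the image of $G_{F'}$, which contradicts Theorem \ref{aut}.

Thus $(\Pi\otimes\chi)\boxplus1$ is a discrete tempered parameter for $\mathbf G$, with infinitesimal character $(a,2,0)$. Its two summands have odd dimension, so its centralizer in $\SO_6$ is the center. By the multiplicity formula \cite{Tai19}, every member of its packet is automorphic, up to the outer automorphism at each place. The packet at infinity is $\{V_a\}$. By \eqref{param}, the parameter at $q$ is
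$$(\mu_1\mu_2)^{\pm1}\oplus(\mu_1\mu_2^{-1})^{\pm1}\oplus\chi_q\oplus1.$$
It comes from an unramified unitary character of the torus $\GL_1^2\times\SO(N_K)$, trivial on the last factor. The packet consists of the constituents of the corresponding principal series \cite[\S2.4]{Ar13}. By the Iwasawa decomposition for maximal lattices, one of them has a vector fixed by $\SO(L_q)$, and this property is invariant under the outer automorphism. So the space of automorphic forms on $\mathbf G$ of weight $V_a$ and level $\prod_q\SO(L_q)$ is not zero. This space is the sum of the $V_a^{\SO(L)}$ over the proper classes in $\mathcal G_D$.
\end{proof}

This completes the proof of Theorem \ref{crit}.

\subsection{Invariants of Weyl groups}

Each $L\in\mathcal G_D$ glues with $N_K$ to an even unimodular lattice, that is, to $\mathsf E_8$. The element $1\in N_K$ is a root, with orthogonal complement $\mathsf E_7$. Hence $L=\mathsf E_7\cap\lambda^\perp$ for a weight $\lambda$ of $\mathsf E_7$ with $\lambda\cdot\lambda=D/2$, and we may take $\lambda$ dominant. In Bourbaki's numbering, the fundamental weights $\lambda_1,\ldots,\lambda_7$ have norms $2,\frac72,6,12,\frac{15}2,4,\frac32$. The only other non-zero dominant weight of norm at most $\frac{11}2$ is $\lambda_1+\lambda_7$. This determines the root system of $L$ for $D\leq11$.

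Let $\mathsf W$ be its Weyl group, acting on $\R^6$. We choose basic invariants $f_0=x\cdot x,f_1,\ldots,f_5$. Let $n_D$ be the least even degree of a monomial in $f_1,\ldots,f_5$ which involves at least two of them. We find
$$\begin{array}{c|c|c|c|c}
D&\lambda&\text{roots of }L&\text{degrees of }f_1,\ldots,f_5&n_D\\ \hline
3&\lambda_7&\mathsf E_6&5,6,8,9,12&14\\
4&\lambda_1&\mathsf D_6&4,6,6,8,10&10\\
7&\lambda_2&\mathsf A_6&3,4,5,6,7&8\\
8&\lambda_6&\mathsf D_5+\mathsf A_1&2,4,5,6,8&6\\
11&\lambda_1+\lambda_7&\mathsf D_5&1,4,5,6,8&6
\end{array}$$

\begin{pro}\label{empty}
For these $D$, for $a$ odd with $5\leq a<n_D$, and for $L\in\mathcal G_D$, we have $V_a^{\SO(L)}=0$.
\end{pro}

\begin{proof}
We realize $V_a$ as the space of $1$-forms on $\R^6$ with harmonic polynomial coefficients of degree $a-2$, with zero divergence and zero contraction with the Euler field. Restriction to the unit sphere is injective on this space, and its image consists of coclosed forms. A form fixed by $\mathsf W\cap\SO(6)$ is the sum of an invariant and an anti-invariant form under $\mathsf W$.

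By Solomon's theorem \cite{Sol63}, the invariant polynomial differential forms are generated by the $f_i$ and the $df_i$. The Hodge star of an anti-invariant $1$-form is an invariant $5$-form. If it is non-zero, its coefficients have degree at least $25,21,15,14,13$ in the five cases, which exceeds $a-2$.

An invariant element of $V_a$ is a linear combination of forms $f_0^{k_0}\cdots f_5^{k_5}\,df_i$ of total degree $a-1$. On the sphere, $f_0=1$ and $df_0=0$. What remains of each term has even degree less than $n_D$, so it involves a single $f_i$, and it is exact. A form on the sphere which is both exact and coclosed is zero.
\end{proof}

\section{The $K$-groups}

We now prove Theorem \ref{main}. Its entries are the groups $K_{2a}(\cO_K)$ for the pairs $(D,a)$ of Proposition \ref{empty}.

\emph{The primes $2$ and $3$.} The Galois module $\mu_{12}^{\otimes2}$ is trivial, and $\cO_K[1/p]$ has cohomological dimension $2$. Since $a$ is odd, \eqref{QL} gives $K_{2a}(\cO_K)/12\cong K_2(\cO_K)/12$. By \cite{Ta73}, $K_2(\cO_K)$ is trivial for $D=3,4,8,11$, and has order $2$ for $D=7$. This determines the $2$- and $3$-primary parts.

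\emph{The plus part.} For $p\geq5$, it is $K_{2a}(\Z)\otimes\Z_p$. The odd part of the order of $K_{2a}(\Z)$ is the absolute value of the numerator of $\zeta(-a)$ \cite{We05}. It is $1$ for $a=5,7,9,13$, and $691$ for $a=11$.

\emph{The minus part.} If $p$ satisfies $(REG)$, it vanishes by Theorem \ref{crit} and Proposition \ref{empty}. The only primes dividing the numerators of $\zeta(-3),\zeta(-5),\ldots,\zeta(-15)$ are $691$ and $3617$. The values $L(-2,\chi),L(-4,\chi),\ldots$ which occur in $(REG)$ are
$$\begin{array}{c|l}
D=3&-2/9,\quad 2/3,\quad -14/3,\quad 2\cdot809/27,\quad -2\cdot1847/3,\quad 2\cdot7\cdot13^2\cdot47/3\\
D=4&-1/2,\quad 5/2,\quad -61/2,\quad 5\cdot277/2\\
D=7&-16/7,\quad 32,\quad -16\cdot73\\
D=8&-3,\quad 3\cdot19\\
D=11&-6,\quad 2\cdot3\cdot5^2\cdot17/11
\end{array}$$
So a prime $p\geq5$ which does not satisfy $(REG)$ is at most $31$, or is one of
$$47,\quad61,\quad73,\quad277,\quad691,\quad809,\quad1847,\quad3617.$$
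For these primes we appeal to \cite{ST07}, which determines the non-zero even components of the $p$-class group of $K(\mu_p)$ for $D<200$ and $5\leq p<200000$. For our pairs $(D,a)$ and the primes just listed, $\chi\omega^{-a}$ is not among their characters, and the minus part of $K_{2a}(\cO_K)\otimes\Z_p$ vanishes. This concludes the proof. \qed

\end{document}
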